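\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbf N}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\sF}{\mathsf F}
\newcommand{\sA}{\mathsf A}
\newcommand{\act}{\curvearrowright}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hou}{Hou}
\DeclareMathOperator{\ab}{ab}

\begin{document}

\title{Measurable retracts of finitely presented simple groups}
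\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely presented group has solvable word problem if and only if it is a measurable retract of a finitely presented simple group. Every bounded cohomology class then extends to the simple group with the same norm, and the embedding can be chosen to preserve stable commutator length. The simple groups are Thompson-like groups built from golden ratio carets, and they preserve a probability measure. The most basic of them are sofic and inner amenable without being amenable.
\end{abstract}
\maketitle

\section*{Introduction}

Brothier and Seelig developed simplicity criteria for forest-skein groups in order to find finitely presented simple groups with unusual properties \cite{BS24,BS25}. Behind this lies a general question: which features of a group can occur in a finitely presented simple group? For finitely generated subgroups the answer is now known, since OpenAI has proved the Boone--Higman conjecture: solvability of the word problem is the only restriction \cite{BH,OA1}. In this article we show that a finitely presented group with solvable word problem can be placed in a finitely presented simple group \emph{together with all of its bounded cohomology}.

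\medskip{\bf Simplicity by compression.}
The simplicity proofs of \cite{BS24} use an action in which every proper compact set can be moved into every non-empty open set. The same mechanism applies to Thompson's groups $T$ and $V$ and to the twisted Brin--Thompson groups of Belk and Zaremsky \cite{BZ}, which are the simple groups used in \cite{OA1}. Compression has a cost. Twisted Brin--Thompson groups are boundedly acyclic \cite{WWZZ}, so embedding a group in one of them erases its stable commutator lengths and the $\ell^1$-seminorm on its homology.

There are finitely presented simple groups that behave differently. Caprace and Fujiwara found Kac--Moody examples with an infinite-dimensional space of quasimorphisms \cite{CF}. OpenAI constructed an amenable example, which preserves a measure on a Cantor space \cite{OA2}. Neither construction takes an arbitrary group as input.

\medskip{\bf Motivations and aims.}
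Bounded cohomology classes always extend from a retract, but a simple group has no proper non-trivial retracts. We therefore replace homomorphisms by cocycles. Call a subgroup $G\subset H$ a \emph{measurable retract} if there are a measure-preserving action of $H$ on a probability space $\Omega$ and a measurable map $c:H\times\Omega\to G$ such that
$$c(hh',\omega)=c(h,h'\omega)\,c(h',\omega)\quad\text{and}\quad c(g,\omega)=g\ \text{ for all } g\in G.$$
In Monod's language \cite{Monod}, the identity of $G$ extends to a randomorphism from $H$ to $G$. Our aim is to determine the finitely presented measurable retracts of finitely presented simple groups.

\medskip{\bf Content of the article and main results.}
Section \ref{sec:prelim} collects facts on cocycles and full groups. The main result is the following.

\begin{mainthm}[Section \ref{sec:embedding}]\label{thm:A}
For a finitely presented group $G$ the following are equivalent:
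\begin{enumerate}
\item $G$ has solvable word problem.
\item $G$ is a measurable retract of a finitely presented simple group $\Sigma$.
\end{enumerate}
In this case $G\subset\Sigma$ can be chosen so that, for all $n$:
\begin{enumerate}
\item[(a)] the restriction $H^n_b(\Sigma;\R)\to H^n_b(G;\R)$ has an isometric linear right inverse;
\item[(b)] the map $H_n(G;\R)\to H_n(\Sigma;\R)$ preserves the $\ell^1$-seminorm; and
\item[(c)] $\scl_\Sigma(g)=\scl_G(g)$ for all $g\in[G,G]$.
\end{enumerate}
\end{mainthm}

Unlike the Boone--Higman theorem, this statement is false for finitely generated groups, see Example \ref{ex:sharp}. The proof uses the preprint \cite{OA1} at one point, Lemma \ref{lem:tape}, to obtain a permutation group. The simple group itself comes from a different construction, which does not depend on \cite{OA1}.

\medskip{\bf Golden groups.}
Let $\tau=(\sqrt5-1)/2$, so that $\tau+\tau^2=1$. A caret in Cleary's group, the first example of \cite{BS24}, divides an interval into parts of relative sizes $\tau$ and $\tau^2$ \cite{Cleary,BNR}. We use such carets in three directions, as in Brin's group $3V$ \cite{Brin}, and in one further direction for each point of a set $S$ on which a group $\Lambda$ acts. We then keep only those rearrangements of $m$ copies of the space that \emph{preserve measure}. This gives the \emph{golden group} $\sF_m(\Lambda)$ of Section \ref{sec:golden}. It is a relative of the group of reversible Turing machines \cite{BKS}.

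Call an action $\Lambda\act S$ \emph{admissible} if
\begin{itemize}
\item $\Lambda$ is finitely presented and its abelianisation $\Lambda_{\ab}$ is finite;
\item for each $k$ the action on $S^k$ has finitely many orbits and finitely generated stabilisers; and
\item every non-trivial element moves infinitely many points.
\end{itemize}
The trivial group acting on the empty set is allowed.

\begin{mainthm}[Section \ref{sec:golden}]\label{thm:B}
Let $\Lambda\act S$ be admissible and let $m\geqslant16$. The derived subgroup $\Sigma$ of $\sF_m(\Lambda)$ is simple, finitely presented, and of finite index. If $|\Lambda_{\ab}|$ divides $m$, then $\Lambda$ is a measurable retract of $\Sigma$ through a continuous cocycle over a Cantor space.
\end{mainthm}

Finite presentability is the main difficulty. The usual argument for Thompson-like groups merges arbitrary pairs of leaves, which is impossible once leaves have different measures. In Section \ref{sec:fp} we prove a general criterion instead. Its outline follows \cite{OA2}: work with several copies of the space, transport $3$-cycles to control the kernel of a finitely presented cover, and then use the Schur multiplier. In \cite{OA2} the relations among clopen sets are obtained from plane geometry. Here they come from a presentation of Boolean powers (Lemma \ref{lem:boolean}), and the action need not be free.

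The golden ratio matters. The homology of the underlying groupoid is assembled from that of $\Lambda$ with coefficients in $\Z[\tau]$, which is a finitely generated abelian group. Dyadic carets would give $\Z[1/2]$, which is not.

\medskip{\bf Examples.}
Theorem \ref{thm:A} transfers known phenomena to simple groups.

\begin{maincor}[Section \ref{sec:examples}]\label{cor:C}
\leavevmode
\begin{enumerate}
\item There is a finitely presented simple group $\Sigma$ such that $H^n_b(\Sigma;\R)$ has uncountable dimension for every $n\geqslant2$.
\item Stable commutator length takes transcendental values, and irrational algebraic values, in finitely presented simple groups.
\item Let $M$ be a closed connected oriented smooth manifold of dimension at least $4$ such that $\pi_1(M)$ has solvable word problem. Then $M$ is oriented bordant to a connected manifold with the same simplicial volume and with simple fundamental group.
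\end{enumerate}
\end{maincor}

The golden groups are already of interest when $\Lambda$ is trivial.

\begin{maincor}[Section \ref{sec:sofic}]\label{cor:D}
There is a finitely presented simple group that is sofic, is inner amenable, and contains a non-abelian free group.
\end{maincor}

Cornulier found a sofic group that is not a limit of amenable groups \cite{Cor11}, and Kerr and Tucker-Drob found finitely generated simple groups that are inner amenable but not amenable \cite{KTD}. We know of no earlier example of either kind that is both simple and finitely presented.

\medskip{\bf Further questions.}
We do not determine the higher finiteness properties of golden groups. We also leave open which infinitely presented groups satisfy item (2) of Theorem \ref{thm:A}.

\section{Measurable retracts and full groups}\label{sec:prelim}

\medskip{\bf Conventions.}
Homology is integral unless coefficients are shown. A group is \emph{superperfect} if $H_1$ and $H_2$ vanish. We write $[m]=\{1,\dots,m\}$. For a compact totally disconnected space $X$ and a discrete group $B$, let $C(X,B)$ be the group of locally constant maps $X\to B$. For $U\subset X$ clopen, $b_U$ is the map equal to $b$ on $U$ and to $e$ elsewhere, and $B_U=\{b_U:b\in B\}$. A homeomorphism $\gamma$ acts by $\gamma\cdot b_U=b_{\gamma U}$.

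\subsection{Measurable retracts}
A \emph{cocycle} from $H$ to $G$ means a measurable cocycle $c:H\times\Omega\to G$ over a measure-preserving action on a probability space $(\Omega,\nu)$, with $G$ and $H$ countable. It is \emph{bounded} if each $c(h,\cdot)$ takes finitely many values.

\begin{lemma}\label{lem:glue}
\leavevmode
\begin{enumerate}
\item A measurable retract of a measurable retract is a measurable retract.
\item Let $H=G*_CK$. Suppose there is a cocycle $c$ from $K$ to $G$ with $c(\gamma,\omega)=\gamma$ for all $\gamma\in C$. Then $G$ is a measurable retract of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given retractions $c':K\times\Omega'\to H$ and $c:H\times\Omega\to G$, let $K$ act on $\Omega'\times\Omega$ by $k(\omega',\omega)=(k\omega',c'(k,\omega')\omega)$ and use $c(c'(k,\omega'),\omega)$.

(2) Let $H\act\Omega^{H/K}$ be the co-induced action. It has a $K$-equivariant factor map onto $\Omega$, along which we pull back $c$. A cocycle over this action is the same thing as a homomorphic section of $L^0(\Omega^{H/K},G)\rtimes H\to H$. We have a section over $K$ given by $c$ and one over $G$ given by the identity of $G$. They agree on $C$, so they extend to $H$.
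\end{proof}

Integrating cochains along a cocycle is a standard technique, see \cite{GG,Monod}.

\begin{proposition}\label{prop:transfer}
Let $G\subset H$ be a measurable retract with cocycle $c$. Then items \textup{(a)} and \textup{(b)} of Theorem \ref{thm:A} hold for $G\subset H$. Item \textup{(c)} holds if $c$ is bounded, and also if $H^2(H;\R)\to H^2(G;\R)$ is injective.
\end{proposition}

\begin{proof}
For a bounded $G$-invariant function $f$ on $G^{n+1}$ put
$$c^*f(h_0,\dots,h_n)=\int f\big(c(h_0^{-1},\omega)^{-1},\dots,c(h_n^{-1},\omega)^{-1}\big)\,d\nu(\omega).$$
This is $H$-invariant by the cocycle identity and invariance of $\nu$. So $c^*$ is a cochain map of norm at most $1$ and a right inverse of restriction. This gives (a), and (b) follows by duality \cite{Gromov}.

Bavard's formula for $\scl$ as a stable filling norm \cite[Section 2.4]{Cal}, combined with the Hahn--Banach theorem, reads
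$$\scl_G(g)=\lim_{n\to\infty}\frac1{4n}\sup\{\varphi(g^n):\ \varphi:G\to\R,\ \|\delta\varphi\|_\infty\leqslant1\}$$
for $g\in[G,G]$. Since $\scl_H\leqslant\scl_G$, it is enough to find, for each such $\varphi$, a map $\psi:H\to\R$ that agrees with $\varphi$ on $[G,G]$ and has $\|\delta\psi\|_\infty\leqslant1$. If $c$ is bounded, take $\psi(h)=\int\varphi(c(h,\omega))\,d\nu$. In the other case, $c^*\delta\varphi$ restricts to a coboundary on $G$, so it equals $\delta\psi$ for some $\psi$. Then $\psi-\varphi$ is a homomorphism on $G$ and vanishes on $[G,G]$.
\end{proof}

\subsection{Previous results on full groups}
Let $\cG$ be an \'etale groupoid of germs of partial homeomorphisms of a Cantor space $X$. Let $\cG_m$ be its product with the full equivalence relation on $[m]$. It acts on $X\times[m]$, and we call the elements of $[m]$ \emph{tracks}.

A \emph{transport} is a homeomorphism between clopen subsets of $X\times[m]$ with all germs in $\cG_m$. The \emph{full group} $\sF_m$ consists of the transports of $X\times[m]$ onto itself. Three transports $f_1,f_2,f_3$ with a common domain and disjoint images define a \emph{$3$-cycle} $f_1(x)\mapsto f_2(x)\mapsto f_3(x)\mapsto f_1(x)$, which fixes all other points. The $3$-cycles generate a normal subgroup $\sA_m\lhd\sF_m$.

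The groupoid $\cG_m$ is \emph{minimal} if all orbits are dense. It has \emph{comparison} if a clopen set $U$ can be transported into a non-empty clopen set $V$ whenever $\nu(U)<\nu(V)$ for all invariant probability measures $\nu$. We write $H_*(\cG)\simeq H_*(\cG_m)$ for groupoid homology \cite{Matui}.

\begin{theorem}[Nekrashevych, Li]\label{thm:previous}
Assume that $\cG_m$ is minimal.
\begin{enumerate}
\item The group $\sA_m$ is simple.
\item Assume also that $\cG_m$ has comparison, that $H_0(\cG)$ and $H_2(\cG)$ are finitely generated, and that $H_1(\cG)$ is finite. Then $(\sF_m)_{\ab}$ is finite and $H_2([\sF_m,\sF_m])$ is finitely generated.
\end{enumerate}
\end{theorem}

Item (1) is \cite[Theorem 1.1]{Nek}. For (2), Li constructs a connective spectrum $\mathbb K$ with homology $H_*(\cG)$ such that $\sF_m$ has the homology of $\Omega_0^\infty\mathbb K$ and $[\sF_m,\sF_m]$ has the homology of its universal cover \cite[Theorems A and B, Corollary 5.20]{Li}. So the two groups in (2) are $\pi_1\mathbb K$ and $\pi_2\mathbb K$. The first is finite by the exact sequence $H_0(\cG)\otimes\Z/2\to\pi_1\mathbb K\to H_1(\cG)$. The second is finitely generated by Serre's form of the Hurewicz theorem.

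\section{A criterion for finite presentability}\label{sec:fp}

\subsection{Boolean powers}
If $B$ is perfect, then $[B_U,B_V]=B_{U\cap V}$. Hence $C(X,B)$ is generated by $B_X$ and the $B_U$, for $U$ in any family of clopen sets separating points. Call an action on $X$ \emph{expansive} if the translates of finitely many clopen sets separate points.

\begin{lemma}\label{lem:boolean}
Let $B$ be superperfect and $X=\{0,1\}^I$. For $J\subset I$ let $C_J\subset C(X,B)$ consist of the maps that depend only on the coordinates in $J$. Then $C(X,B)$ is the colimit of the groups $C_J$ with $|J|\leqslant3$.
\end{lemma}

\begin{proof}
Taking a directed limit, we may assume that $I$ is finite. Let $L$ be the colimit. It is perfect, it is generated by the groups $C_{\{i\}}$, and the natural map $\pi:L\to B^X$ is onto.

For $i\in I$ and $\epsilon\in\{0,1\}$ let $L_{i,\epsilon}\subset L$ be generated by the groups $B_U$, where $U\subset\{x:x_i=\epsilon\}$ is a cylinder on at most two coordinates. The subgroups $L_{i,0}$ and $L_{i,1}$ generate $L$. They commute, because a generator of each lies in a common $C_J$ with $|J|\leqslant3$, where their supports are disjoint. By Gr\"un's lemma $\bar L=L/Z(L)$ has trivial centre, so $\bar L=\bar L_{i,0}\times\bar L_{i,1}$.

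Any direct factor $K$ of $\bar L$ is perfect, and so
$$K=[K,\bar L]=(K\cap\bar L_{i,0})\times(K\cap\bar L_{i,1}).$$
By induction $\bar L=\prod_{x\in X}\bar L_x$, where $\bar L_x=\bigcap_i\bar L_{i,x_i}$. The projection $L\to\bar L_x$ kills $L_{i,1-x_i}$. It therefore takes the same value on $f\in C_{\{i\}}$ as on the constant map $f(x)$. Thus it factors through $\pi$ followed by evaluation at $x$. This holds for all $x$, so $\ker\pi$ is central. As $L$ is perfect and $B^X$ is superperfect, $\pi$ is an isomorphism.
\end{proof}

\begin{definition}
Let a finitely presented group $\Gamma$ act on a Cantor space $X$, not necessarily faithfully.
\begin{enumerate}
\item The action is \emph{finitely presented} if $C(X,B)\rtimes\Gamma$ is finitely presented for every finite superperfect group $B$.
\item The action has \emph{finitely many local relations} if there is a finite set $\cR$ of pairs $(\rho,W)$, with $\rho\in\Gamma$ acting trivially on the clopen set $W$, such that the following holds. Every $\gamma\in\Gamma$ with trivial germ at a point $x$ is a product of elements $\eta^{-1}\rho^{\pm1}\eta$ with $(\rho,W)\in\cR$ and $\eta x\in W$.
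\end{enumerate}
\end{definition}

A finitely presented action is expansive, since $C(X,B)$ is then generated by the translates of finitely many maps.

\begin{lemma}\label{lem:actions}
Let $\Gamma$ be finitely presented.
\begin{enumerate}
\item Let $\Gamma$ act on an infinite set $I$ with finitely generated point stabilisers and finitely many orbits on $I^3$. Then $\Gamma\act\{0,1\}^I$ is finitely presented.
\item Let $\Gamma\act X$ be finitely presented. Let $\iota$ be a homeomorphism commuting with the action of a finitely generated subgroup $\Gamma_1\subset\Gamma$ that acts expansively. Then the action of $\langle\Gamma,\iota\mid[\iota,\Gamma_1]=e\rangle$ is finitely presented.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{lem:boolean}, $C(\{0,1\}^I,B)$ has a presentation whose generators are the elements of the finite groups $C_{\{i\}}$, with finitely many relations for each triple of indices. To present the semidirect product, add to $\Gamma$ the generators for one index $i$ in each orbit, make them commute with a finite generating set of the stabiliser of $i$, and impose the relations for one triple in each orbit.

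(2) The group $C(X,B)$ is generated by the $\Gamma_1$-translates of a finite set $Y$. Add to $C(X,B)\rtimes\Gamma$ a generator $\iota$, the relations $[\iota,\Gamma_1]=e$, and the relations $\iota y\iota^{-1}=\iota\cdot y$ for $y\in Y$. The elements $y$ satisfying the last relation form a $\Gamma_1$-invariant subgroup, which is therefore all of $C(X,B)$.
\end{proof}

\subsection{From actions to full groups}

\begin{theorem}\label{thm:criterion}
Let $\Gamma\act X$ be a finitely presented action with finitely many local relations, let $\cG$ be its groupoid of germs, and let $m\geqslant16$. If $\sA_m$ has finite index in $\sF_m$ and $H_2(\sA_m)$ is finitely generated, then $\sA_m$ is finitely presented.
\end{theorem}

\begin{proof}
Let $B$ be the double cover of $\Alt(m)$, which is superperfect. Write $(i\,j\,k)\in B$ for the unique lift of order three of the corresponding $3$-cycle. Lifts of disjoint $3$-cycles commute. For $J\subset[m]$ let $B(J)$ be the preimage of $\Alt(J)$. If $|J|\geqslant5$, then $B(J)$ is perfect, and for any distinct $p,q\in J$ it is generated by the elements $(l\,p\,q)$ with $l\in J\setminus\{p,q\}$.

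Put $N=C(X,B)$, $N_J=C(X,B(J))$ and $D=\Gamma^m$. Write $\gamma^{(k)}\in D$ for $\gamma$ placed in the $k$th factor, and $\Delta:\Gamma\to D$ for the diagonal. Let $E$ be the quotient of $N*D$ by the relations:
\begin{enumerate}
\item[(R1)] $\Delta(\gamma)n\Delta(\gamma)^{-1}=\gamma\cdot n$ for $\gamma\in\Gamma$ and $n\in N$;
\item[(R2)] $\Gamma^{(k)}$ commutes with $N_{[m]\setminus\{k\}}$;
\item[(R3)] the constant subgroup $B_X$ conjugates $D$ by permuting its factors;
\item[(R4)] $\rho^{(k)}$ commutes with $B_W$ for $(\rho,W)\in\cR$ and $k\in[m]$.
\end{enumerate}

The group $E$ is finitely presented. Indeed, (R1) alone gives the finitely presented amalgam $(N\rtimes\Gamma)*_\Gamma D$. Next, $\Delta(\Gamma)$ normalises $\Gamma^{(k)}$ and the action is expansive, so it is enough to impose (R2) for finitely many pairs of elements. The families (R3) and (R4) are clearly finite.

Let $n(x,i)=(x,n(x)i)$ and $d(x,i)=(d_ix,i)$. This defines a homomorphism $\pi:E\to\sF_m$. From (R1) and (R2) we get
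\begin{equation}\label{eq:constant}
dnd^{-1}=\gamma\cdot n\quad\text{if $n\in N_J$ and $d_j=\gamma$ for all $j\in J$.}
\end{equation}

A \emph{triple} $t$ consists of a non-empty clopen set $U\subset X$ and pairs $(\gamma_a,i_a)\in\Gamma\times[m]$ for $a=1,2,3$, such that the maps $f_a:U\to X\times[m]$, $x\mapsto(\gamma_ax,i_a)$ have disjoint images. It is \emph{spread} if its three tracks are distinct. For spread $t$ define
$$c(t)=d\,(i_1\,i_2\,i_3)_U\,d^{-1}\in E,\quad\text{where $d\in D$ and $d_{i_a}=\gamma_a$.}$$
By (R2) this does not depend on $d$.

For $d\in D$ let $dt$ be the triple with pairs $(d_{i_a}\gamma_a,i_a)$. Say that $n\in N$ is \emph{adapted} to $t$ if each $j_a=n(\gamma_ax)i_a$ is independent of $x\in U$. In that case let $nt$ be the triple with pairs $(\gamma_a,j_a)$.

\medskip{\bf Claim 1: If $t$ and $nt$ are spread, then $nc(t)n^{-1}=c(nt)$.}

For constant $n$ this follows from (R3). Multiplying by a constant, we may then assume that $nt=t$. This means that $n(x)$ fixes $i_a$ whenever $x\in\gamma_aU$. Fix two tracks $p,q$ not occurring in $t$. Then $n$ is a product of elements $(l\,p\,q)_W$ such that $W\cap\gamma_aU=\varnothing$ if $l=i_a$.

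Consider one such element. Let $a$ be the index with $l=i_a$ if there is one, and put $a=1$ otherwise. Choose $d$ in the definition of $c(t)$ with $d_l=d_p=d_q=\gamma_a$. By \eqref{eq:constant},
$$d^{-1}(l\,p\,q)_W\,d=(l\,p\,q)_{\gamma_a^{-1}W}.$$
This commutes with $(i_1\,i_2\,i_3)_U$, since either the tracks or the clopen sets are disjoint. So $n$ commutes with $c(t)$, which proves the claim.

\medskip
Now let $t$ be any triple. For the tracks $k$ occurring in $t$, choose disjoint five-element sets $J_k\ni k$. The sets $\gamma_aU$ with $i_a=k$ are disjoint, so some $n_k\in N_{J_k}$ moves them to distinct tracks of $J_k$. Then $n=\prod_kn_k$ is adapted to $t$ and $nt$ is spread. Define
$$c(t)=n^{-1}c(nt)n.$$
By Claim 1, every adapted $n$ with $nt$ spread gives the same element. It follows that $nc(t)n^{-1}=c(nt)$ for all $t$ and all adapted $n$. Also, $c(t)$ is the product of the elements obtained by restricting $t$ to the parts of any clopen partition of $U$.

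\medskip{\bf Claim 2: For $d\in D$ we have $dc(t)d^{-1}=c(dt)$.}

Choose $J_k$ and $n$ as above, and suppose first that $d$ is constant on each $J_k$. By \eqref{eq:constant}, the element $n'=dnd^{-1}=\prod_kd_k\cdot n_k$ lies in $N$. It is adapted to $dt$, and $n'(dt)=d(nt)$. The claim is immediate for the spread triple $nt$, so
$$dc(t)d^{-1}=n'^{-1}c(d(nt))\,n'=c(dt).$$
If a track $l$ does not occur in $t$, then we may choose the $J_k$ to avoid $l$, as $m\geqslant16$. Hence $\Gamma^{(l)}$ commutes with $c(t)$. Every $d$ is the product of an element constant on each $J_k$ and of elements of such groups $\Gamma^{(l)}$, so the claim follows.

\medskip{\bf Claim 3: The element $c(t)$ depends only on the maps $f_1,f_2,f_3$.}

Suppose that we replace one $\gamma_a$ by an element that agrees with it on $U$. Using the local relations and compactness, and subdividing $U$, we reduce to the case where the new element is $\gamma_a\eta^{-1}\rho^{\pm1}\eta$ with $(\rho,W)\in\cR$ and $\eta U\subset W$. The same $n$ makes both triples spread, so we may assume that they are spread. After conjugating by $\Delta(\eta)$, it remains to show that $\rho^{(k)}$ commutes with $B_{\eta U}$, where $k=i_a$.

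The subgroup $B([m]\setminus\{k\})$ normally generates $B$. Thus $B_{\eta U}$ is generated by the $B_W$-conjugates of $B([m]\setminus\{k\})_{\eta U}$. These commute with $\rho^{(k)}$ by (R2) and (R4), which proves the claim.

\medskip
Let $E_0\subset E$ be generated by all the $c(t)$. Every $n\in N$ becomes adapted after subdividing $U$. So induction on word length shows the following: for any $g\in E$, after subdividing $U$, we have $gc(t)g^{-1}=c(t')$ for a triple $t'$ with maps $\pi(g)\circ f_a$. Hence $E_0$ is the normal closure of $N$, and in particular it is perfect. By Claim 3, $\ker\pi$ centralises $E_0$.

Every $3$-cycle is a product of elements $\pi(c(t))$, so $E_0$ is a perfect central extension of $\sA_m$. Therefore $E_0\cap\ker\pi$ is a quotient of $H_2(\sA_m)$ and is finitely generated. The group $E/E_0$ is a quotient of $D$ in which the factors are identified by (R3), so it is finitely generated abelian. Thus $\ker\pi$ is finitely generated and $\pi(E)$ is finitely presented. So is its finite index subgroup $\sA_m$.
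\end{proof}

\section{Golden groups}\label{sec:golden}

\begin{center}{\bf In this section $\Lambda\act S$ is admissible and $m\geqslant16$.}\end{center}

\subsection{Construction}
Let $I=([3]\times\N)\sqcup S$ and $X=\{0,1\}^I$. We call the elements of $I$ \emph{cells}. A point $(x_1,x_2,x_3,y)$ of $X$ consists of three \emph{stacks} $x_i\in\{0,1\}^\N$ and a \emph{tape} $y\in\{0,1\}^S$. Let $\mu$ be the product measure in which each cell is $0$ with probability $\tau$ and $1$ with probability $\tau^2$. We use the same letter for the measure of total mass $m$ on $X\times[m]$.

A \emph{brick} is a set obtained by specifying a prefix of each stack and finitely many tape cells. Its \emph{depth} is the number of specified $0$'s plus twice the number of specified $1$'s. A brick of depth $n$ has measure $\tau^n$. Specifying one more cell splits it into bricks of depths $n+1$ and $n+2$: this is the golden caret.

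The wreath product $\Theta=(\bigoplus_S\Z/2)\rtimes\Lambda$ acts on $\{0,1\}^S$ by flipping and permuting cells. A \emph{move} is a partial homeomorphism
$$(w_1x_1,w_2x_2,w_3x_3,y)\mapsto(w_1'x_{\sigma^{-1}(1)},\,w_2'x_{\sigma^{-1}(2)},\,w_3'x_{\sigma^{-1}(3)},\,\theta y),$$
where the $w_i,w_i'$ are finite words, $\sigma\in\Sym(3)$ and $\theta\in\Theta$. Let $\cV$ be the groupoid of germs of moves.

Non-trivial elements of $\Lambda$ move infinitely many cells. So a move that is the identity on a non-empty open set has $\sigma=e$, $\theta=e$ and $w_i=w_i'$. Consequently a germ determines $\sigma$, $\theta$, and the change in length of each stack. This gives a continuous homomorphism
$$q:\cV\to Q=(\Z^3\rtimes\Sym(3))\times\Lambda.$$
Let $|\cdot|:Q\to\Z$ be the homomorphism given by the total change in length.

A move sends all sufficiently small bricks onto bricks. The change in depth is a continuous homomorphism $h:\cV\to\Z$, and the move locally multiplies $\mu$ by $\tau^h$.

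\begin{definition}
Let $\cG=\ker h$. The \emph{golden group} $\sF_m(\Lambda)=\sF_m$ is the full group of $\cG_m$. It consists of the measure-preserving homeomorphisms of $X\times[m]$ that are locally given by a move and a change of track.
\end{definition}

\subsection{Simplicity}

\begin{lemma}\label{lem:comparison}
If $U,V\subset X\times[m]$ are clopen and $\mu(U)\leqslant\mu(V)$, then $U$ can be transported into $V$. In particular $\cG_m$ is minimal and has comparison.
\end{lemma}

\begin{proof}
Cut $U$ and $V$ into bricks that all specify the same set of tape cells. Two such bricks of equal depth are related by a transport. By splitting along the first stack we may assume, for any large $n$, that all depths are $n$ or $n+1$. Let $a_n$ and $b_n$ be the numbers of bricks of these two depths in $V$, minus the corresponding numbers in $U$. Then
$$a_n\tau^n+b_n\tau^{n+1}=\mu(V)-\mu(U)\quad\text{and}\quad(a_{n+1},b_{n+1})=(a_n+b_n,a_n).$$
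If the measures are equal, then $a_n=b_n=0$ since $\tau$ is irrational. Otherwise $a_n$ and $b_n$ are eventually positive by the Perron--Frobenius theorem. In both cases we can match the bricks of $U$ with bricks of $V$.
\end{proof}

The next argument is standard; we follow the version in \cite[Section 3]{OA2}.

\begin{lemma}\label{lem:simple}
We have $\sA_m=[\sF_m,\sF_m]$, and this group is simple.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:previous}, $\sA_m$ is simple. It is non-abelian, hence perfect. So it is enough to show that $\sF_m/\sA_m$ is abelian.

Fix a brick $K$ with $5\mu(K)\leqslant m/4$. Let $g\in\sF_m$ be supported in a clopen set $Z$ with $\mu(Z)\geqslant m/4$. By Lemma \ref{lem:comparison} there are a copy $U\subset Z$ of $K$ and three disjoint copies $W_1,W_2,W_3$ of $K$ in $Z\setminus(U\cup gU)$. A $3$-cycle on $(U,W_1,W_2)$ followed by a suitable $3$-cycle on $(W_1,gU,W_3)$ agrees with $g$ on $U$. So $g$ is congruent modulo $\sA_m$ to an element supported in $Z\setminus U$.

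Repeating this, we find that every coset has a representative supported in a clopen set of measure less than $m/4$. Given two such representatives, conjugating one of them by a $3$-cycle makes their supports disjoint. Hence their cosets commute.
\end{proof}

\subsection{Homology}

\begin{lemma}\label{lem:homology}
The groups $H_0(\cG)$ and $H_2(\cG)$ are finitely generated, and $H_1(\cG)$ is finite.
\end{lemma}

\begin{proof}
Let $\tilde\cG$ be the skew product of $\cG$ by $q$. It acts on $X\times Q$, a germ $g$ at $x$ sending $(x,p)$ to $(gx,q(g)p)$. Let $t$ be an indeterminate, and put $u=t+t^2$ and $M=\Z[t,u^{-1}]$.

\medskip{\bf Claim: We have $H_0(\tilde\cG)\simeq M$ and $H_j(\tilde\cG)=0$ for $j>0$.}

The group $\Sym(3)\times\Lambda$ acts on $X$ with germs in $\cG$. So $X\times\Z^3$ meets every orbit, and restricting to it does not change homology.

Fix $L\in\N$ and a finite set $J\subset S$. For $(x,n)\in X\times\Z^3$ with all $n_i\geqslant-L$, delete the cells of $J$ and the first $L+n_i$ cells of the $i$th stack. Record what remains, together with the depth of what was deleted. This is a local homeomorphism. Its fibres are the classes of an open subgroupoid, which is equivalent to a space and so has no higher homology. As $L$ and $J$ grow, these subgroupoids exhaust the restriction of $\tilde\cG$. Hence $H_j(\tilde\cG)=0$ for $j>0$.

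For a brick $K$ of depth $d$ with $r$ specified cells, send $K\times\{p\}$ to $t^du^{|p|-r}$. This is additive under splitting, because $t+t^2=u$, and it is invariant under $\tilde\cG$. It therefore defines a surjection $H_0(\tilde\cG)\to M$.

For large $L$ and $J$, any given class in $H_0(\tilde\cG)$ is an integer combination of sets $K\times\{n\}$, where $K$ specifies exactly the cells deleted above. Two such sets of the same depth $d$ are equivalent, and their image is $t^du^{-3L-|J|}$. These images are linearly independent for distinct $d$. So the map is injective, which proves the claim.

\medskip
The spectral sequence of a skew product \cite[Theorem 3.8]{Matui} now gives $H_*(\cG)\simeq H_*(Q;M)$. Here $p\in Q$ acts on $M$ by $u^{|p|}$, up to a choice of sign in the exponent.

Let $Z_0\subset\Z^3$ be the sum-zero subgroup, which acts trivially on $M$. Multiplication by $u-1$ on $M$ is injective with cokernel $\Z[t]/(t^2+t-1)=\Z[\tau]$. The spectral sequence of $Z_0\lhd\Z^3$ thus gives an isomorphism
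$$H_j(\Z^3;M)\simeq\textstyle\bigwedge^jZ_0\otimes\Z[\tau].$$
It is equivariant for $\Sym(3)\times\Lambda$, which acts through its action on $Z_0$. These abelian groups are finitely generated and $\Sym(3)\times\Lambda$ is finitely presented. By the spectral sequence of $\Z^3\lhd Q$, the group $H_n(Q;M)$ is finitely generated for $n\leqslant2$. The terms contributing to $H_1$ are
$$(\Sym(3)\times\Lambda)_{\ab}\otimes\Z[\tau]\quad\text{and}\quad(Z_0)_{\Sym(3)}\otimes\Z[\tau],$$
and both are finite.
\end{proof}

\subsection{A finitely presented action}
Let $\Hou$ be Houghton's group of permutations of $[3]\times\N$ that are eventually a translation on each ray. It is finitely presented \cite[Section 5]{Brown}. It contains all finitary permutations, and the pointwise stabiliser of any finite set is isomorphic to $\Hou$. The group
$$\Gamma_0=(\Hou\rtimes\Sym(3))\times\Lambda$$
permutes the cells, and so acts on $X$ with germs in $\cG$.

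\begin{lemma}\label{lem:Gamma}
There is a finitely presented action $\Gamma\act X$ whose groupoid of germs is $\cG$.
\end{lemma}

\begin{proof}
The action of $\Gamma_0$ is finitely presented by Lemma \ref{lem:actions}(1). We enlarge it finitely many times using Lemma \ref{lem:actions}(2).

A \emph{gate} is a measure-preserving homeomorphism that applies a permutation of $\{0,1\}^J$ to a finite set $J$ of cells and leaves the other cells unchanged. Its germs lie in $\cG$. It commutes with the pointwise stabiliser of $J$ in $\Hou\times\Lambda$. This stabiliser is finitely generated, and it acts expansively because it has finitely many orbits on $I$. So we may add any finite set of gates.

For each $\Lambda$-orbit in $S$ we add a gate that transposes one of its cells with a stack cell. The resulting group contains all finitary permutations of $I$. We also add the gate $\kappa$ that swaps the second and third cells of the first stack when its first cell is $1$.

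The first stack begins with exactly one word $w\in\{00,01,1\}$. Let $\iota$ exchange the prefixes $00$ and $1$ of the first stack and fix the prefix $01$. Both exchanged words have depth $2$, so the germs of $\iota$ lie in $\cG$. For a digit $\epsilon$ define
\begin{align*}
\alpha(wx_1,\epsilon x_2,x_3,y)&=(w\epsilon x_1,x_2,x_3,y),\\
\beta(x_1,\epsilon x_2,x_3,y)&=(x_1,x_2,\epsilon x_3,y).
\end{align*}
Then $\beta\in\Hou$ and $\alpha\in\kappa\Hou$. The homeomorphism $\iota$ commutes with $\alpha$, $\beta$ and $\Lambda$. The group generated by these acts expansively: powers of $\beta$ bring any digit of the last two stacks to the top of the second stack, and powers of $\alpha$ do the same for any digit after $w$ on the first stack. So we may add $\iota$. Let $\Gamma$ be the resulting group.

It remains to show that each $g\in\cG$ is the germ of an element of $\Gamma$. Inverting $g$, we may assume that $k=|q(g)|\geqslant0$, and we induct on $k$. The germ $g$ maps a brick onto a brick of the same depth with $k$ more specified cells. So the source brick specifies $k$ more $1$'s than the target.

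If $k>0$, a finitary permutation brings a $1$ to the top of the first stack, and $\iota$ then increases the total length by one. Dividing $g$ by this germ lowers $k$. If $k=0$, multiplying by an element of $\Gamma_0$ makes $q(g)$ trivial. Then $g$ changes finitely many cells and preserves the number of $1$'s among them, so it is the germ of a finitary permutation.
\end{proof}

\begin{lemma}\label{lem:local}
This action has finitely many local relations.
\end{lemma}

\begin{proof}
Fix a finite generating set of $\Gamma$. For $x\in X$ let $\cG_x\subset\cV_x$ be the sets of germs with source $x$. The group $\Gamma$ acts transitively on $\cG_x$, and the stabiliser of the unit consists of the elements with trivial germ at $x$. We view $\cG_x$ as a Schreier graph. Below, \emph{bounded} always means bounded independently of $x$.

We show that there is $R$ such that filling all loops of length at most $R$ makes every $\cG_x$ simply connected. This suffices. Indeed, for a word $\rho$ the set $W_\rho$ of points at which $\rho$ has trivial germ is clopen, since $\rho$ is piecewise a move. We can then take for $\cR$ the pairs $(\rho,W_\rho)$ with $\rho$ of length at most $R$.

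An element of $\cV_x$ is uniquely the germ of a prefix replacement on each stack, followed by an element of $\Sym(3)\times\Theta$. The germs at $x$ of prefix replacements on the $i$th stack are the vertices of a tree $\mathbb T_i$. The three neighbours of a vertex are obtained by deleting the top digit, by adding a $0$ on top, and by adding a $1$ on top. The group $\Theta$ is finitely presented \cite[Theorem 1.1]{Cor06}. So $\Sym(3)\times\Theta$ is the vertex set of a simply connected Rips complex $Z$ for a right-invariant word metric. Thus $\cV_x$ is the vertex set of the simply connected complex
$$P=\mathbb T_1\times\mathbb T_2\times\mathbb T_3\times Z.$$

Two vertices $g,g'$ are at bounded distance in $P$ exactly when $g'g^{-1}$ lies in a fixed compact subset of $\cV$. The subgroupoid $\cG$ is closed in $\cV$, and it is the increasing union of the open sets of germs of words of length at most $k$. So on $\cG_x$, bounded distance in $P$ is equivalent to bounded distance in the Schreier graph.

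The function $h$ on $\cV_x$ is a sum of functions on the four factors, and it varies boundedly along edges. Add to the summand on $Z$ a proper colouring of its vertices by finitely many numbers in $[0,1)$, and extend affinely. This gives a Morse function $\hat h:P\to\R$ in the sense of Bestvina and Brady.

Each ascending or descending link is the join of the corresponding links in the four factors. The three links coming from the trees are non-empty, so the join is simply connected. By \cite[Corollary 2.6]{BB}, each slab $\hat h^{-1}([-K,K])$ is simply connected.

Take a loop in $\cG_x$ and join its successive vertices by edge paths of bounded length in $P$. The resulting loop lies in a slab with $K$ bounded. Fill it by a disc in this slab and triangulate the disc finely. Each point of the slab is at bounded distance from $\cG_x$: pass to a nearby vertex, delete top digits until $h\leqslant0$, and add $0$'s until $h=0$. Moving the vertices of the triangulation into $\cG_x$ in this way fills the original loop by loops of bounded length in the Schreier graph.
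\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Lemma \ref{lem:simple}, the group $\Sigma=\sA_m$ is simple. By Lemmas \ref{lem:comparison} and \ref{lem:homology} and Theorem \ref{thm:previous}, it has finite index in $\sF_m$ and $H_2(\Sigma)$ is finitely generated. By Lemmas \ref{lem:Gamma} and \ref{lem:local} and Theorem \ref{thm:criterion}, it is finitely presented.

Embed $\Lambda$ in $\sF_m$ by $\lambda(x,i)=(\lambda x,i)$. This element is a product of $m$ conjugates of $\lambda$ acting on the first track only. So it lies in $\Sigma$ when $|\Lambda_{\ab}|$ divides $m$. For $g\in\Sigma$ and $\omega\in X\times[m]$ let $c(g,\omega)$ be the $\Lambda$-component of the value of $q$ on the germ of $g$ at $\omega$. This is a continuous cocycle over an action preserving the probability measure $\mu/m$, and $c(\lambda,\omega)=\lambda$.
\end{proof}

\section{The embedding theorem}\label{sec:embedding}

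It remains to pass from a given group to one with an admissible action. We first make the abelianisation finite. For this we use the measure equivalence between lattices in the universal cover of $\mathrm{PSL}_2(\R)$, which is studied in \cite{DT}.

\begin{lemma}\label{lem:finite-ab}
Let $G$ be finitely presented with solvable word problem. Then $G$ is a measurable retract of a finitely presented group $H$ with solvable word problem and finite abelianisation, and $\scl_H=\scl_G$ on $[G,G]$.
\end{lemma}

\begin{proof}
Let $L$ be the universal cover of $\mathrm{PSL}_2(\R)$, with centre $\langle z\rangle$. Let $\Pi\subset L$ be the preimage of the $(2,3,7)$ triangle group. It is the fundamental group of an aspherical homology $3$-sphere \cite{Milnor}. So $\Pi$ is finitely presented and perfect, and $H^2(\Pi;\R)=0$. Its word problem is solvable, and so is membership in $\langle z\rangle$, which is the word problem of the triangle group.

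The preimage of a free lattice $\Phi\subset\mathrm{PSL}_2(\R)$ is a lattice $\Phi\times\langle z\rangle\subset L$. Let $s$ be a Borel section of $L\to\Omega=L/(\Phi\times\langle z\rangle)$. The $\langle z\rangle$-component of $s(\gamma\omega)^{-1}\gamma s(\omega)$ is a cocycle $c$ from $\Pi$ to $\langle z\rangle$, and $c(z,\omega)=z$.

If $G_{\ab}$ is infinite, choose $g\in G$ with non-zero image under a homomorphism $\chi:G\to\Z$. Put $G'=G*_{g=z}\Pi$. This group is finitely presented, and its first Betti number is one less than that of $G$. Membership in $\langle g\rangle$ is decidable using $\chi$, so $G'$ has solvable word problem by the normal form theorem.

By Lemma \ref{lem:glue}(2), $G$ is a measurable retract of $G'$. The map $H^1(G;\R)\to H^1(\langle g\rangle;\R)$ is onto, so the Mayer--Vietoris sequence shows that $H^2(G';\R)\to H^2(G;\R)$ is injective. By Proposition \ref{prop:transfer}, $\scl$ is preserved. The lemma follows by induction on the first Betti number.
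\end{proof}

\begin{lemma}\label{lem:tape}
Let $H$ be finitely presented with solvable word problem and finite abelianisation. Then $H$ is a retract of a group with an admissible action.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{OA1}, $H$ embeds in a finitely presented group that acts faithfully and $2$-transitively on a countable set with finitely generated point stabilisers. The twisted Brin--Thompson group $P$ of this action is simple and contains $H$ \cite{BZ}, and it is finitely presented \cite[Theorem A]{Zar}.

Let $O$ be the set of non-empty proper clopen subsets of the Cantor space on which $P$ acts. Any two non-empty clopen sets can be cut into the same number of dyadic bricks. So the $P$-orbit of a tuple in $O^k$ is determined by which atoms of its Venn diagram are non-empty. Its stabiliser is a direct product of copies of $P$, one for each non-empty atom. Every non-trivial element moves infinitely many clopen sets. Thus $P\act O$ is admissible.

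Let $K=(\bigoplus_OP)\rtimes P$ and $\Lambda=K\rtimes H$, where $H$ conjugates each summand and commutes with the top copy of $P$. Then $H$ is a retract of $\Lambda$. The group $K$ is perfect, and it is finitely presented by \cite[Theorem 1.1]{Cor06}. So $\Lambda$ is finitely presented and $\Lambda_{\ab}=H_{\ab}$ is finite.

Let $\Lambda$ act on $S=O\times O$ as follows. The top copy of $P$ acts on the first coordinate, $H$ acts on the second coordinate, and the summand indexed by $o$ acts on the fibre $\{o\}\times O$. Already $K$ has finitely many orbits on each $S^k$.

An element with non-trivial top component moves infinitely many fibres. An element with trivial top component and with image $h\neq e$ in $H$ acts as $h$ on almost every fibre. Any other non-trivial element acts on some fibre as a non-trivial element of $P$. So every non-trivial element moves infinitely many points.

Finally, let $J\subset S$ be finite, with projection $J_0\subset O$ and fibres $J_o$. Write $P_{(\cdot)}$ for pointwise stabilisers. The pointwise stabiliser of $J$ in $K$ is
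$$\prod_{o\in J_0}P_{(J_o)}\times\Big(\Big(\bigoplus_{O\setminus J_0}P\Big)\rtimes P_{(J_0)}\Big),$$
which is finitely generated. The pointwise stabiliser in $\Lambda$ maps onto $H$, because the action of $h\in H$ can be undone on the finitely many fibres over $J_0$. So it is finitely generated as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Finitely generated subgroups of finitely presented simple groups have solvable word problem \cite{BH}, so (2) implies (1).

Assume (1). Lemma \ref{lem:finite-ab}, Lemma \ref{lem:tape}, and Theorem \ref{thm:B} with $m=16|\Lambda_{\ab}|$ give a chain
$$G\subset H\subset\Lambda\subset\Sigma.$$
Each group is a measurable retract of the next, and $\Sigma$ is finitely presented and simple. This gives (2) by Lemma \ref{lem:glue}(1), and then (a) and (b) by Proposition \ref{prop:transfer}. The first inclusion preserves $\scl$ by Lemma \ref{lem:finite-ab}. The other two do so because their cocycles are bounded. This gives (c).
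\end{proof}

\section{Examples: Bounded cohomology}\label{sec:examples}

\begin{proof}[Proof of Corollary \ref{cor:C}]
(1) Let $G$ be the product of Thompson's group $T$ with the fundamental group of a closed oriented hyperbolic $3$-manifold. It is finitely presented with solvable word problem. Fournier-Facio, L\"oh and Moraschini showed that $H^n_b(G;\R)$ has uncountable dimension for all $n\geqslant2$ \cite{FFLM}. Apply Theorem \ref{thm:A}(a).

(2) Zhuang found transcendental values of $\scl$ in lifts of Stein--Thompson groups to the line \cite{Zhuang}. Fournier-Facio and Lodha found irrational algebraic values in the lift of the circle version of Cleary's group \cite{FFL}. These groups are finitely presented. They have solvable word problem, since they act by piecewise linear maps defined over a number field. Apply Theorem \ref{thm:A}(c).

(3) Let $\pi_1(M)\subset\Sigma$ be as in Theorem \ref{thm:A}, and consider the induced map $M\to B\Sigma$. Since $\Sigma$ is finitely presented and $\dim M\geqslant4$, finitely many surgeries on $0$-spheres and circles produce a bordant map $M'\to B\Sigma$ that is an isomorphism on fundamental groups. The fundamental classes of $M$ and $M'$ have the same image in $H_*(\Sigma;\R)$. By Gromov's mapping theorem \cite{Gromov} and Theorem \ref{thm:A}(b), the seminorm of this image equals the simplicial volume of both manifolds.
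\end{proof}

\begin{example}\label{ex:sharp}
{\bf Finite generation is not enough.} Let $X=\{0,1\}^\Z$ and $G=C(X,T)\rtimes\Z$, where $\Z$ acts by the shift. This group has solvable word problem. It is finitely generated because $T$ is finitely generated and perfect.

For each shift-invariant probability measure $\nu$, the formula $c(fn,x)=f(n\cdot x)$ defines a cocycle from $G$ to $T$. Pulling back the bounded Euler class gives a class $e_\nu\in H^2_b(G;\R)$. Its restriction to $T_U$ is $\nu(U)$ times the Euler class, which is non-zero in $H^2(T;\R)$. So the images of the $e_\nu$ span an infinite-dimensional subspace of $H^2(G;\R)$. They cannot all extend to a finitely presented group. By Proposition \ref{prop:transfer}, $G$ is not a measurable retract of any finitely presented group.
\end{example}

\section{Examples: Sofic simple groups}\label{sec:sofic}

\begin{proof}[Proof of Corollary \ref{cor:D}]
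Take $\Lambda$ trivial, $S$ empty and $m=16$. Let $\Sigma$ be the finitely presented simple group of Theorem \ref{thm:B}.

\medskip{\bf Claim 1: The group $\Sigma$ is sofic.}

The kernel of $q$ is contained in the tail equivalence relation, and $Q$ is virtually abelian. So the orbit equivalence relation of $\cG_m$ is amenable, and hence hyperfinite \cite{CFW}. As $\mu$ has full support, $\Sigma$ embeds in the measurable full group of this relation. Countable subgroups of that full group are sofic \cite{EL}.

\medskip{\bf Claim 2: The group $\Sigma$ is inner amenable.}

We adapt the idea of \cite{KTD}. Let $K$ be a finite symmetric generating set of $\Sigma$, and let $\epsilon>0$ be small. Almost every point has trivial isotropy in $\cG_m$, because its stacks are not eventually periodic and no two of them share a tail. By hyperfiniteness, the orbit of some such point $y$ contains a non-empty finite set $\Phi$ with $|k\Phi\setminus\Phi|\leqslant\epsilon|\Phi|$ for all $k\in K$. All orbits of $\Sigma$ are infinite, so $|\Phi|\geqslant1/\epsilon$.

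For each $z\in\Phi\cup K\Phi$ there is a unique germ from $y$ to $z$. On a small clopen neighbourhood of $y$ these germs extend to transports $f_z$ with disjoint images, such that $kf_z=f_{kz}$ for $k\in K$ and $z\in\Phi$. Consider the set of $3$-cycles defined by triples of distinct points of $\Phi$. Conjugation by $k\in K$ moves at most a proportion $3\epsilon$ of them out of this set. Letting $\epsilon\to0$ gives a conjugation-invariant mean on $\Sigma\setminus\{e\}$.

\medskip{\bf Claim 3: The group $\Sigma$ contains a non-abelian free group.}

We use the colouring argument of van Douwen, see \cite{EM}. Placed back to back, the last two stacks form a bi-infinite sequence, on which the map $\beta$ of Lemma \ref{lem:Gamma} acts as the shift. So $\beta^2$ is the shift on colourings of the edges of $\Z$ by four colours. For three of the colours define an involution: it moves the origin across an adjacent edge of that colour, provided that neither neighbour of this edge has the same colour. These involutions are piecewise powers of $\beta$, so they lie in $\sF_m$.

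Every reduced word in the three colours can be read from the origin in some aperiodic colouring, with the fourth colour on both sides. So the involutions generate $\Z/2*\Z/2*\Z/2$. The claim follows, since $\Sigma$ has finite index in $\sF_m$.
\end{proof}

As $\Sigma$ is simple and finitely presented, the class of groups that do not contain it is closed under subgroups, extensions, directed unions and limits of marked groups. This class contains all amenable groups. So $\Sigma$ is a sofic group that cannot be reached from amenable groups by any combination of these operations.

\end{document}
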